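# The long-range Ising model in three dimensions: breakdown of the formula $\eta=2-\alpha$ below $\alpha=2$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the critical Ising model on $\mathbb Z^3$ with couplings $|x-y|^{-3-\alpha}$ and prove that
$$\langle\sigma_0\sigma_x\rangle\le C|x|^{-1-\eta_0},$$
where $C$ and $\eta_0>0$ do not depend on $\alpha$. Hence the Fisher–Ma–Nickel formula $\eta=2-\alpha$ fails on an interval of values of $\alpha$ below $2$, as Sak predicted in 1973. On this interval, the bonds of macroscopic length can be removed from a large box with asymptotically no effect on the critical measure.

## 1. Introduction

### 1.1. Overview

The critical behavior of a ferromagnet with couplings $|x-y|^{-d-\alpha}$ depends on $\alpha$. In 1972, Fisher, Ma and Nickel [10] predicted that the exponent $\eta$ defined by $\langle\sigma_0\sigma_x\rangle=|x|^{-(d-2+\eta)+o(1)}$ satisfies
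$$\eta=2-\alpha\qquad\text{for all }0<\alpha<2,\tag{1.1}$$
and takes its short-range value $\eta_{\rm SR}$ for $\alpha>2$. A year later, Sak [21] argued that (1.1) must stop being valid before $\alpha$ reaches $2$. In his picture, the tail of the interaction is irrelevant as soon as $\alpha>2-\eta_{\rm SR}$.

The location of this crossover has been debated ever since. Sak's picture is supported by simulations [15, 6] and by the field theory of Behan, Rastelli, Rychkov and Zan [7]. It was questioned by Picco [19], and recent works [22, 13] place the end of the long-range regime back at $\alpha=2$.

Rigorous work has concentrated on the range where (1.1) is true. The infrared bound [11, 4] gives $\langle\sigma_0\sigma_x\rangle\le C_\alpha|x|^{\alpha-d}$ for $\alpha<2$, that is, $\eta\ge2-\alpha$. Chen and Sakai [9] proved equality for spread-out models with $d>2\alpha$. Lohmann, Slade and Wallace [14] proved it for weakly coupled $|\varphi|^4$ models with $\alpha$ slightly above $d/2$. To our knowledge, the exponent in the infrared bound has not been improved in three dimensions for any $\alpha<2$.

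In this paper we show that, for $d=3$ and $\alpha$ close enough to $2$, formula (1.1) is false and the long bonds are irrelevant.

The proof builds on three groups of ideas. The first is the spectral analysis behind the sliding-scale infrared bound of Aizenman and Duminil-Copin [3], which Panis [18] extended to long-range interactions. The second is Pohlmeyer's theorem [20] that a Wightman field with the two-point function of the massless free field is free. We prove a four-point version of it for lattice models, assuming neither rotation invariance nor the existence of a scaling limit. The third is a lower bound on the fourth Ursell function with a single bubble diagram in the denominator, in the spirit of Aizenman and Graham [5]. An inequality of this kind is already known: see [23, Lemma 5.2] and the earlier work quoted there. We include a proof of the version that we use.

### 1.2. Definitions and main results

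Let $|\cdot|$ be the Euclidean norm. For $\alpha>0$, set $J(x)=|x|^{-3-\alpha}$ for $x\in\mathbb Z^3\setminus\{0\}$. The Ising model on a finite set $V\subset\mathbb Z^3$ gives $\sigma\in\{\pm1\}^V$ a probability proportional to
$$\exp\Big(\beta\sum_{\{x,y\}\subset V}J(x-y)\sigma_x\sigma_y\Big).$$
We denote by $\langle\cdot\rangle=\langle\cdot\rangle_{\alpha,\beta}$ its limit as $V\uparrow\mathbb Z^3$, and write $G(x)=\langle\sigma_0\sigma_x\rangle$. The critical point $\beta_c=\beta_c(\alpha)$ is the supremum of the $\beta$ for which $G$ is summable. By [2], it is also the threshold for spontaneous magnetization.

**Theorem 1.1 (Uniform decay).** *There are absolute constants $\eta_0\in(0,1)$ and $C<\infty$ such that, for all $\alpha>0$, all $\beta\le\beta_c(\alpha)$ and all $x\ne0$,*
$$\langle\sigma_0\sigma_x\rangle_{\alpha,\beta}\le C|x|^{-1-\eta_0}.$$

For a fixed $\alpha<2$, a bound with some positive exponent already follows from the infrared bound. The content of the theorem is that the exponent does not degenerate as $\alpha\uparrow2$. Under (1.1), the magnetization at scale $L$ would be of order $L^{(3+\alpha)/2+o(1)}$. We obtain instead the following.

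**Corollary 1.2 (Failure of the Fisher–Ma–Nickel formula).** *Let $2-\eta_0<\alpha<2$, let $\beta=\beta_c$, and put $s=\alpha+\eta_0-2>0$. Then*
$$|x|^{3-\alpha}\langle\sigma_0\sigma_x\rangle\le C|x|^{-s},$$
*so (1.1) is false. Moreover, for every bounded, compactly supported $f$ and every $L\ge1$,*
$$\Big\langle\Big(L^{-(3+\alpha)/2}\sum_xf(x/L)\sigma_x\Big)^2\Big\rangle\le C_fL^{-s}.$$

Both bounds are immediate from Theorem 1.1, the second by summation. The next result gives a precise meaning to the irrelevance of the tail.

**Theorem 1.3 (Irrelevance of long bonds).** *Let $\alpha$ and $s$ be as in Corollary 1.2, and put $\delta=s/(6+2s)$. Let $\mu$ be the critical measure. Let $\mu_L$ be the measure obtained, at the same temperature, by deleting all bonds that are longer than $L^{1-\delta}$ and have an endpoint in $[-L,L]^3$. Then, for $L\geq1$,*
$$\|\mu-\mu_L\|_{\rm TV}\le CL^{-s/4}.$$

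**Remark 1.4.** These results establish the qualitative part of Sak's prediction in three dimensions. They do not identify the crossover point with $2-\eta_{\rm SR}$, nor the exponents beyond it with the short-range ones. The constant $\eta_0$ comes from a compactness argument and is not explicit.

### 1.3. Brief outline of the proof

We compare the Fourier transform of $G$ with $|p|^{-2}$ along a coordinate axis. The ratio is monotone in $|p|$. If Theorem 1.1 were false, there would be a sequence of models, with varying $\alpha$, in which this ratio is almost constant over longer and longer ranges of scales.

In Section 2 we rescale the magnetization field inside these ranges. Reflections in coordinate and diagonal planes force its covariance to converge to $1/(4\pi|x-y|)$. The limiting fourth Ursell function is then harmonic in each variable outside the box spanned by the other three. It also has a constant sign, and potential theory shows that it vanishes.

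In Section 3 we bound the same Ursell function away from zero using random currents, which gives a contradiction. Theorem 1.3 is proved in Section 4. The consequences of reflection positivity that we need are proved in Appendix A.

## 2. Proof of the uniform bound using scaling limits of the magnetization field

### 2.1. The general strategy

Throughout this section $\beta<\beta_c$. Then $\hat G(p)=\sum_xG(x)e^{ip\cdot x}$ is continuous, nonnegative, and invariant under signed permutations of the coordinates. Set
$$\varepsilon(q)=2(1-\cos q),\qquad Z(q)=\varepsilon(q)\hat G(qe_1)\quad(0<q\le\pi).$$
We use the convention $1/0=\infty$ and regard the constant function $\infty$ as concave. The following lemma is proved in Appendix A. Its constants do not depend on $\alpha$ or $\beta$.

**Lemma 2.1.**

*(i) Let $\theta$ be the reflection in a plane $\{x_i=a\}$, with $a\in\mathbb Z$. If $F$ and $F'$ are real functions of finitely many spins on opposite sides of the plane, then $\langle FF'\rangle^2\le\langle F\,\theta F\rangle\langle F'^2\rangle$.*

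*(ii) For fixed $p_2,p_3$, the quantity $1/\hat G(p)$ is a nondecreasing concave function of $\varepsilon(p_1)$.*

*(iii) The function $Z$ is nondecreasing, and $Z\le96$.*

*(iv) Let $k=(\kappa,\kappa,p_3)$ with $0\le\kappa\le\pi/2$. There is a function $A\ge0$ such that $1/A(q)$ is a concave function of $\varepsilon(q)$ and*
$$A(q)\le\hat G\big(k+q(e_1-e_2)\big)\le A(q)+48\qquad(0\le q\le\pi/2).$$

*(v) For nonzero $p\in[-\pi,\pi]^3$ and nonzero $x\in\mathbb Z^3$,*
$$\hat G(p)\le C\,\frac{Z(|p|_\infty)}{|p|^2},\qquad G(x)\le C\,\frac{Z(1/|x|)}{|x|}.$$

In view of (v), we want to show that $Z(q)$ decays like a power of $q$, uniformly in the model. The obstruction is the following.

**Definition 2.2.** A *flat sequence* consists of models $(\alpha_n,\beta_n)$ with $\beta_n<\beta_c(\alpha_n)$, scales $L_n\to\infty$, and numbers $z_n>0$, such that the corresponding functions $Z_n$ satisfy:

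- (F1) $Z_n(r/L_n)/z_n\to1$ for every $r>0$;
- (F2) $Z_n(q)\le2z_n(1+L_nq)^{1/4}$ for all $q\in(0,\pi]$;
- (F3) $z_n\ge L_n^{-1/4}$.

Its *renormalized magnetization field* is
$$\Phi_n(f)=(z_nL_n^5)^{-1/2}\sum_xf(x/L_n)\sigma_x,\qquad f\in C_c(\mathbb R^3).$$

Recall the fourth Ursell function
$$U_4(x_1,\dots,x_4)=\langle\sigma_{x_1}\sigma_{x_2}\sigma_{x_3}\sigma_{x_4}\rangle-\sum_{\text{pairings}}\langle\sigma_{x_i}\sigma_{x_j}\rangle\langle\sigma_{x_k}\sigma_{x_l}\rangle.$$
Aizenman's identity, recalled in (3.2) below, shows that for each of the three pairings
$$0\le-U_4(x_1,\dots,x_4)\le2G(x_i-x_j)G(x_k-x_l).\tag{2.1}$$
The covariance of $\Phi_n$ and minus its fourth cumulant are given by the positive measures
$$\mathcal G_n=\frac1{z_nL_n^5}\sum_{x,y}G_n(x-y)\,\delta_{(x,y)/L_n},\qquad
\mathcal U_n=\frac{-1}{(z_nL_n^5)^2}\sum_{x_1,\dots,x_4}U_{4,n}(x_1,\dots,x_4)\,\delta_{(x_1,\dots,x_4)/L_n}.$$
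Write $K(x)=1/(4\pi|x|)$. Theorem 1.1 will follow from three propositions.

**Proposition 2.3.** *Along a flat sequence, $\mathcal G_n$ converges vaguely to $K(x-y)\,dx\,dy$.*

**Proposition 2.4.** *Along a flat sequence, $\mathcal U_n$ converges vaguely to $0$.*

**Proposition 2.5.** *Let $f:\mathbb Z^3\to[0,\infty)$ have finite support, and let $\Lambda$ be finite and nonempty. Put $h=G*f$ and $B=\max_{v\in\Lambda}\sum_{v'\in\Lambda}G(v-v')^2$. Then*
$$-\sum_{x_1,\dots,x_4}U_4(x_1,\dots,x_4)\prod_{i=1}^4f(x_i)\ \ge\ \frac1{2048\,B}\sum_{v\in\Lambda}h(v)^4.$$

We first explain why they imply the theorem.

*Proof of Theorem 1.1.* **Step 1: there is no flat sequence.** Suppose that there is one. Fix a continuous $f\ge0$, not identically zero, supported in the unit ball. We apply Proposition 2.5 to $f(\cdot/L_n)$ and $\Lambda=\{v:|v|\le L_n\}$.

By Proposition 2.3, for large $n$,
$$\|f\|_\infty\sum_{v\in\Lambda}h(v)\ge z_nL_n^5\,\langle\Phi_n(f)^2\rangle\ge c\,z_nL_n^5.$$
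Hölder's inequality then gives $\sum_\Lambda h^4\ge c\,z_n^4L_n^{11}$. By Lemma 2.1(v), (F2) and (F3),
$$B\le1+Cz_n^2\sum_{0<|x|\le2L_n}|x|^{-2}(L_n/|x|)^{1/2}\le1+Cz_n^2L_n\le Cz_n^2L_n.$$
Therefore
$$\mathcal U_n(f^{\otimes4})\ge\frac{c\,z_n^4L_n^{11}}{z_n^2L_n\cdot z_n^2L_n^{10}}=c>0,$$
which contradicts Proposition 2.4.

**Step 2: power decay of $Z$.** We claim that there are $C$ and $\eta_0>0$ such that
$$Z(q)\le Cq^{\eta_0}\qquad\text{for all }\alpha>0,\ \beta<\beta_c(\alpha),\ q\in(0,\pi].\tag{2.2}$$
If not, for every $n$ there is a model with $\sup_qZ_n(q)q^{-1/n}>n$. Since $Z_n(q)\le\hat G_n(0)q^2$, the supremum is attained at some $q_n\in(0,\pi]$. Set
$$z_n=Z_n(q_n),\qquad L_n=\frac1{nq_n}.$$
From $nq_n^{1/n}<z_n\le96$ we get $q_n\le(96/n)^n$, so $L_n\to\infty$. By the choice of $q_n$,
$$Z_n(q)\le z_n(nL_nq)^{1/n}\qquad\text{for all }q\in(0,\pi].$$
This gives (F2) for $n\ge4$. For fixed $r>0$ and large $n$ we have $q_n\le r/L_n\le\pi$. Monotonicity of $Z_n$ then yields
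$$z_n\le Z_n(r/L_n)\le z_n(nr)^{1/n},$$
which gives (F1). Finally, $z_n>n(nL_n)^{-1/n}\ge L_n^{-1/4}$ for large $n$. Discarding finitely many terms, we obtain a flat sequence, contrary to Step 1. This proves (2.2), and we may assume $\eta_0<1$.

**Step 3: conclusion.** For $\beta<\beta_c$, the theorem follows from (2.2) and Lemma 2.1(v). By Griffiths' inequalities, the finite-volume two-point function increases both in $\beta$ and in the volume. Hence $G(x)$ is left-continuous in $\beta$, and the bound extends to $\beta_c$. ∎

### 2.2. Scaling limit of the covariance (proof of Proposition 2.3)

For $p\in\mathbb R^3$, define
$$\gamma_n(p)=\frac{z_nL_n^2}{\hat G_n(p/L_n)}\in(0,\infty].$$
By (F1), $\gamma_n(re_1)\to r^2$ for $r>0$. We show that this information on one axis implies $\gamma_n(p)\to|p|^2$ for every $p\ne0$.

*Lower bound.* Let $0\le p_1<R$ and $t_n=\varepsilon(p_1/L_n)/\varepsilon(R/L_n)$, so that $t_n\to p_1^2/R^2$. Concavity in Lemma 2.1(ii) gives, for large $n$,
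$$\gamma_n(p_1,p_2,p_3)\ge(1-t_n)\gamma_n(0,p_2,p_3)+t_n\gamma_n(R,p_2,p_3).$$
Monotonicity in the last two coordinates gives $\gamma_n(R,p_2,p_3)\ge\gamma_n(Re_1)\to R^2$. Letting $n\to\infty$ and then $R\to\infty$, we find
$$\liminf_n\gamma_n(p_1,p_2,p_3)\ge p_1^2+\liminf_n\gamma_n(0,p_2,p_3).$$
Applying this to each coordinate in turn yields
$$\liminf_n\gamma_n(p)\ge|p|^2\qquad\text{for all }p.\tag{2.3}$$

*Upper bound.* Call $p\neq0$ *good* if $\limsup_n\gamma_n(p)\le|p|^2$. We claim that, for $p_1\ge p_2\ge0$,
$$(p_1+p_2,0,p_3)\text{ good}\quad\Longrightarrow\quad(p_1,p_2,p_3)\text{ good}.\tag{2.4}$$
We may assume $p_2>0$. Put $\kappa=(p_1+p_2)/2$ and $k=(\kappa,\kappa,p_3)$, and consider the line $p(q)=k+q(e_1-e_2)$. The two points in (2.4) are $p(\kappa)$ and $p(q_0)$, where $q_0=(p_1-p_2)/2<\kappa$.

Let $A_n$ be given by Lemma 2.1(iv) for the point $k/L_n$, and set $a_n(q)=z_nL_n^2/A_n(q/L_n)$. By (F3), for each fixed $q\ge0$ and large $n$,
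$$0\le\frac1{\gamma_n(p(q))}-\frac1{a_n(q)}\le\frac{48}{z_nL_n^2}\longrightarrow0.$$
Fix $R>\kappa$. Since $p(\kappa)$ is good, $\limsup a_n(\kappa)\le|p(\kappa)|^2$. By (2.3), $\liminf a_n(R)\ge|p(R)|^2$. Concavity gives
$$a_n(\kappa)\ge(1-t_n)a_n(q_0)+t_na_n(R),\qquad\text{where now }\ t_n\to t=\frac{\kappa^2-q_0^2}{R^2-q_0^2}\in(0,1).$$
Since $|p(q)|^2=|k|^2+2q^2$ is affine in $q^2$, we conclude that
$$(1-t)\limsup_n\gamma_n(p(q_0))\le|p(\kappa)|^2-t|p(R)|^2=(1-t)|p(q_0)|^2.$$
This proves (2.4).

Nonzero points of the axes are good. Two applications of (2.4), together with the symmetries of $\hat G_n$, show that every $p\ne0$ is good.

*Passage to position space.* Let $\nu_n=(z_nL_n^2)^{-1}\sum_xG_n(x)\delta_{x/L_n}$. For $g\in C_c^\infty(\mathbb R^3)$,
$$\nu_n(g)=\int_{\mathbb R^3}\frac{\hat g(p)}{\gamma_n(p)}\frac{dp}{(2\pi)^3}.$$
On $[-\pi L_n,\pi L_n]^3$, Lemma 2.1(v) and (F2) give $1/\gamma_n(p)\le C(1+|p|)^{1/4}|p|^{-2}$, so dominated convergence applies there. The function $1/\gamma_n$ is periodic, and its integral over a period cell is $(2\pi)^3L_n/z_n\le CL_n^{5/4}$. Since $\hat g$ decays faster than any power, the other cells contribute $o(1)$ in total.

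Hence $\nu_n\to K(x)\,dx$ vaguely. The measure $\mathcal G_n$ is the image of $\nu_n\otimes L_n^{-3}\sum_y\delta_{y/L_n}$ under $(x,y)\mapsto(x+y,y)$, and the proposition follows. ∎

### 2.3. Vanishing of the fourth cumulant (proof of Proposition 2.4)

By (2.1) and Proposition 2.3, the measures $\mathcal U_n$ are uniformly bounded on compact sets. It suffices to show that every subsequential vague limit is zero. Such a limit is symmetric in its four variables and invariant under simultaneous translations. It has a density $u$ which satisfies, for each pairing,
$$0\le u(x_1,\dots,x_4)\le2K(x_i-x_j)K(x_k-x_l).\tag{2.5}$$

The *box* of a compact set is the smallest product of closed intervals that contains it. The complement of a box in $\mathbb R^3$ is connected.

**Lemma 2.6.** *Let $f_2,f_3,f_4\in C_c(\mathbb R^3)$ be nonnegative. Outside the box of the union of their supports, the bounded function*
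$$g(x)=\int u(x,x_2,x_3,x_4)\prod_{j=2}^4f_j(x_j)\,dx_j$$
*agrees almost everywhere with a harmonic function.*

*Proof.* Each point outside the box is strictly separated from it by some plane $\{x_i=a\}$. Let $f\in C_c^\infty$ be supported in the open half-space containing that point. By Weyl's lemma, it suffices to show that $\int g\,\Delta f=0$. This integral is the limit of minus the joint cumulant of $\Phi_n(\Delta f),\Phi_n(f_2),\Phi_n(f_3),\Phi_n(f_4)$.

Since $K*\Delta f=-f$, Proposition 2.3 gives
$$\langle\Phi_n(\Delta f)\Phi_n(f_j)\rangle\to-\int ff_j=0.$$
So the three pairings in the cumulant tend to zero.

For the fourth moment, choose $a_n\in L_n^{-1}\mathbb Z$ with $a_n\to a$. Let $\theta_n$ and $\theta$ be the reflections in $\{x_i=a_n\}$ and $\{x_i=a\}$. With $F_n=\Phi_n(f_2)\Phi_n(f_3)\Phi_n(f_4)$, Lemma 2.1(i) gives, for large $n$,
$$\langle\Phi_n(\Delta f)F_n\rangle^2\le\big\langle\Phi_n(\Delta f)\,\Phi_n((\Delta f)\circ\theta_n)\big\rangle\,\langle F_n^2\rangle.$$
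The first factor converges to $-\int f\cdot(\Delta f)\circ\theta$, which is zero because the two supports are disjoint. The second factor is bounded. Indeed, Griffiths' first inequality and Newman's Gaussian inequality [17] give
$$\langle F_n^2\rangle\le\langle\Phi_n(f_2+f_3+f_4)^6\rangle\le15\,\langle\Phi_n(f_2+f_3+f_4)^2\rangle^3.\qquad∎$$

For $0<r\le1/10$, let $\rho_r$ be a smooth radial probability density that is positive exactly on the open ball of radius $r$. Put $u_r=u*\rho_r^{\otimes4}$. This function is smooth, nonnegative, symmetric and translation invariant. By Lemma 2.6,

> (H) $u_r$ is harmonic in each variable outside the box of the other three points, enlarged by $2r$ on every side.

We show in three steps that $u=0$. Let $a=(1,0,1)$ and $b=(2,1,0)$.

*Step 1: three points on a line.* Consider $g_r(x)=u_r(x,-3e_1,0,3e_1)$. In (2.5), pair $x$ with the farther of the two points $\pm3e_1$. This gives $g_r(x)\le C/(1+|x|)$ for all $x$, uniformly in $r$. By (H), $g_r$ is harmonic outside the thin box
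$$T_r=[-3-2r,3+2r]\times[-2r,2r]^2.$$
The function $\psi(x)=\int_{-3}^3|x-te_1|^{-1}dt$ is positive and harmonic outside $T_r$, and $\psi\ge c\log(1/r)$ on $T_r$. By the maximum principle, $g_r\le C\psi/\log(1/r)$ outside $T_r$. In particular,
$$u_r(a,-3e_1,0,3e_1)\le\frac{C}{\log(1/r)}.$$

*Step 2: one configuration where $u_r$ vanishes.* By (H), the function $y\mapsto u_r(a,y,0,3e_1)$ is nonnegative and harmonic outside the fixed box
$$[-\tfrac15,\tfrac{16}5]\times[-\tfrac15,\tfrac15]\times[-\tfrac15,\tfrac65].$$
Both $-3e_1$ and $b$ lie outside this box. Harnack's inequality, whose constant here does not depend on $r$, gives
$$u_r(0,a,b,3e_1)\le\frac{C}{\log(1/r)}.$$
Each of the four points $0,a,b,3e_1$ is at $\ell^\infty$-distance at least $1$ from the box of the other three. By Lemma 2.6 and the mean value property, we can therefore change the radii of the four mollifiers within $(0,1/10]$, one at a time, without changing the integral. So the left side does not depend on $r$, and
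$$u_r(0,a,b,3e_1)=0\qquad\text{for all }r\le1/10.\tag{2.6}$$

*Step 3: general configurations.* Let $x_1,\dots,x_4$ have strictly increasing first coordinates, and take $r\le 1/10$ so small that the gaps between these coordinates exceed $2r$. For a large $N$, move the points one at a time, in this order, to
$$Ne_1,\qquad Ne_1+a,\qquad Ne_1+b,\qquad Ne_1+3e_1.$$
Before each move, the moving point has the smallest first coordinate of the four, by more than $2r$. After the move it has the largest, again by more than $2r$. Both positions thus lie in the connected domain described in (H).

A nonnegative harmonic function that vanishes at one point of a connected domain vanishes throughout it. The final configuration is a translate of the one in (2.6). Undoing the four moves, we get $u_r(x_1,\dots,x_4)=0$, so $u=0$ almost everywhere near $(x_1,\dots,x_4)$.

Almost every configuration has distinct first coordinates. By symmetry, $u=0$ almost everywhere. ∎

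## 3. Lower bound on the Ursell function using random currents

This section proves Proposition 2.5. Only finitely many correlations appear in it, so we may work on a finite set $V$ and let $V\uparrow\mathbb Z^3$ at the end. We write $G(x,y)$ for the two-point function on $V$.

### 3.1. Setup

A *current* $\mathbf n$ assigns a nonnegative integer $\mathbf n_b$ to each bond $b=\{x,y\}\subset V$. Its weight is $w(\mathbf n)=\prod_b(\beta J_b)^{\mathbf n_b}/\mathbf n_b!$, where $J_b=J(x-y)$. Let $\partial\mathbf n$ be its set of vertices of odd degree, and let $\mathcal C_{\mathbf n}(x)$ be the cluster of $x$ formed by the bonds with $\mathbf n_b>0$.

We abbreviate $\{x\}\triangle\{y\}$ to $xy$. Then
$$G(x,y)=\sum_{\partial\mathbf n=xy}w(\mathbf n)\Big/\sum_{\partial\mathbf n=\varnothing}w(\mathbf n).$$
Let $\mathbf P^A$ be the probability measure proportional to $w$ on $\{\partial\mathbf n=A\}$. Under $\mathbf P^{A,A'}=\mathbf P^A\otimes\mathbf P^{A'}$, the symbol $\leftrightarrow$ denotes connection in the sum of the two currents.

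We use two consequences of the switching lemma [1]. For every event $\mathcal E$ that depends only on the sum,
$$G(x,y)\,\mathbf P^{xy,\varnothing}[x\leftrightarrow v,\ \mathcal E]=G(x,v)G(v,y)\,\mathbf P^{xv,vy}[\mathcal E].\tag{3.1}$$
Furthermore,
$$U_4(x_1,\dots,x_4)=-2\,G(x_1,x_3)G(x_2,x_4)\,\mathbf P^{x_1x_3,x_2x_4}[x_1\leftrightarrow x_2].\tag{3.2}$$

We also need the bound of [3, Proposition A.3]:
$$G(x,y)\,\mathbf P^{xy,\varnothing}[x\leftrightarrow v,\ x\leftrightarrow v']\le G(x,v)G(v,v')G(v',y)+G(x,v')G(v',v)G(v,y).\tag{3.3}$$
Here is a short derivation, valid for arbitrary ferromagnetic couplings. Let $S$ be the cluster of $v'$ under $\mathbf P^{\varnothing,\varnothing}$, and set
$$X=\frac{G_{V\setminus S}(x,v)}{G(x,v)},\qquad Y=\frac{G_{V\setminus S}(v,y)}{G(v,y)},$$
where a numerator is zero if one of its points lies in $S$. By Griffiths' inequalities, $X,Y\in[0,1]$. Summing over the cluster of $v'$ shows that the event $\{v\not\leftrightarrow v'\}$ has probability $\mathbf E[XY]$ under $\mathbf P^{xv,vy}$, probability $\mathbf E[X]$ under $\mathbf P^{xv,\varnothing}$, and probability $\mathbf E[Y]$ under $\mathbf P^{vy,\varnothing}$. Now (3.3) follows from (3.1) and $1-XY\le(1-X)+(1-Y)$.

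### 3.2. Rerouting a current

Fix an order on the bonds. If $\partial\mathbf n=xv$, the *trail* of $\mathbf n$ from $x$ to $v$ is the following walk $\omega$. It starts at $x$ and stops on its first visit to $v$. From any other vertex, it leaves along the smallest incident bond $b$ that it has so far traversed fewer than $\mathbf n_b$ times. Such a bond exists by parity. We write $\omega[0,t]$ for the set of vertices visited up to time $t$.

Let $\omega,\omega'$ be two walks ending at $v$, and consider the first vertex of $\omega'$ that lies on $\omega$. We define $\tau(\omega,\omega')$ as the first time at which $\omega$ visits this vertex. Joining walks at such a first meeting is a classical device for producing bubble diagrams; see [8]. The next lemma says that the source of a current can be moved from $v$ to $y$ while keeping its trail up to time $\tau$.

**Lemma 3.1.** *Let $\Psi\ge0$ be an increasing function of subsets of $V$. Under $\mathbf P^{xv,yv}$, let $\omega$ and $\omega'$ be the trails of the two currents from $x$ and from $y$ to $v$. Then*
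$$G(x,v)G(y,v)\,\mathbf E^{xv,yv}\big[\Psi(\omega[0,\tau(\omega,\omega')])\big]\le G(x,y)\,\mathbf E^{xy,\varnothing}\big[\Psi(\mathcal C_{\mathbf n}(x))\,\mathbf 1_{\{x\leftrightarrow v\}}\big],$$
*where $\mathbf n$ on the right is the current with sources $xy$.*

*Proof.* Fix the sum $\mathbf m$ of the two currents. On both sides, $\partial\mathbf m=xy$ and $v\in\mathcal C_{\mathbf m}(x)$. Let $M$ be the multigraph with $\mathbf m_b$ labeled edges over each bond $b$, ordered first by bond and then by label. A subset $N\subset M$ defines a current, and each $\mathbf n\le\mathbf m$ arises from exactly $w(\mathbf n)w(\mathbf m-\mathbf n)/w(\mathbf m)$ subsets. So it suffices to prove
$$\sum_{N\subset M:\ \partial N=xv}\Psi(\omega[0,\tau])\le\sum_{N\subset M:\ \partial N=xy}\Psi(\mathcal C_N(x)),\tag{3.4}$$
where $\omega$ and $\omega'$ are the trails of $N$ and $M\setminus N$, and $\tau=\tau(\omega,\omega')$.

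For an arbitrary $N\subset M$, run the following exploration. A token starts at $x$, and the set $E$ of inspected edges starts empty. At each stage, let $e$ be the smallest edge of $M\setminus E$ at the position of the token.

- Stop if the token is at $v$, or if there is no such edge, or if $y$ and $v$ are not connected in $M\setminus(E\cup\{e\})$.
- Otherwise add $e$ to $E$, and move the token across $e$ if $e\in N$.

Let $E(N)$ be the final set. By construction, $y$ and $v$ are connected in $M\setminus E(N)$. Choose a simple path $P(E(N))$ joining them there, by a rule that depends only on the set $E(N)$, and put
$$N^*=N\triangle P(E(N)).$$
The exploration depends on $N$ only through the inspected edges, and $N^*$ agrees with $N$ on these. Hence $E(N^*)=E(N)$, and $N\mapsto N^*$ is an involution. If $\partial N=xv$, then $\partial N^*=xy$.

It remains to check that $\omega[0,\tau]\subset\mathcal C_{N^*}(x)$ when $\partial N=xv$. Identify the $j$th traversal of a bond by $\omega$ with the $j$th edge of $N$ over that bond. Each inspected edge of $N$ is crossed at once, so the token follows $\omega$ along these edges. Let $p=\omega(\tau)$. We claim that the exploration cannot stop before the token reaches $p$.

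Suppose that the token has not yet reached $p$. Then it is not at $v$, and the edge $e$ exists by parity. We make two observations.

1. Every edge of $E\cup\{e\}$ has an endpoint that lies on $\omega$ and differs from $p$. Before its first visit to $p$, the walk $\omega'$ visits no vertex of $\omega$. So $y$ is connected to $p$ in $M\setminus(E\cup\{e\})$.
2. The edges of $N$ in $E\cup\{e\}$ are among the first $\tau$ edges of $\omega$. So the remaining edges of $\omega$ connect $p$ to $v$ in $M\setminus(E\cup\{e\})$.

Thus none of the stopping conditions holds, which proves the claim. The first $\tau$ edges of $\omega$ therefore belong to $N\cap E(N)\subset N^*$. Since $\Psi$ is increasing, (3.4) follows. ∎

### 3.3. Four independent trails

**Lemma 3.2.** *Let $\omega_1,\dots,\omega_4$ be independent, identically distributed finite walks ending at $v$, and put $\tau_{ij}=\tau(\omega_i,\omega_j)$. Then*
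$$\mathbb P\big[\omega_1[0,\tau_{13}]\cap\omega_2[0,\tau_{24}]\ne\varnothing\big]\ge\frac1{32}.$$

*Proof.* The vertex $\omega_1(\tau_{12})$ is the first vertex of $\omega_2$ on $\omega_1$. Since $\omega_2(\tau_{21})$ also lies on $\omega_1$, the walk $\omega_2$ visits $\omega_1(\tau_{12})$ no later than time $\tau_{21}$. So $\omega_1[0,\tau_{12}]$ and $\omega_2[0,\tau_{21}]$ always intersect. It is therefore enough that $\tau_{13}\ge\tau_{12}$ and $\tau_{24}\ge\tau_{21}$.

Given $(\omega_1,\omega_2)$, these two events are independent. Call their conditional probabilities $\xi$ and $\xi'$. Given $\omega_1$, the times $\tau_{12}$ and $\tau_{13}$ are independent with the same law, which implies $\mathbb P[\xi\le t]\le t$ for all $t\geq 0$. The same holds for $\xi'$. Hence both exceed $1/4$ with probability at least $1/2$, and $\mathbb E[\xi\xi']\ge1/32$. ∎

### 3.4. Proof of Proposition 2.5

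Define a finite measure on four points and four currents $(\mathbf n_1,\mathbf n_1',\mathbf n_2,\mathbf n_2')$ by
$$\mathbf M=\sum_{x_1,\dots,x_4}\Big(\prod_if(x_i)\Big)G(x_1,x_3)G(x_2,x_4)\;\delta_{(x_1,\dots,x_4)}\otimes\mathbf P^{x_1x_3,\varnothing}\otimes\mathbf P^{x_2x_4,\varnothing}.$$
Let
$$\mathcal A=\{\mathcal C_{\mathbf n_1}(x_1)\cap\mathcal C_{\mathbf n_2}(x_2)\ne\varnothing\},\qquad I=\Lambda\cap\mathcal C_{\mathbf n_1+\mathbf n_1'}(x_1)\cap\mathcal C_{\mathbf n_2+\mathbf n_2'}(x_2).$$
Let $D$ be the left side of the inequality in Proposition 2.5. On $\mathcal A$, the points $x_1$ and $x_2$ are connected in $\mathbf n_1+\mathbf n_2$. So (3.2) gives
$$\mathbf M[\mathcal A]\le D/2.\tag{3.5}$$

Fix $v\in\Lambda$ with $h(v)>0$. Sample a point $x$ with probability $f(x)G(x,v)/h(v)$, then a current with law $\mathbf P^{xv}$, and take its trail. Apply Lemma 3.2 to four independent copies of this trail.

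The indicator that two sets intersect is increasing in each set. We may therefore apply Lemma 3.1 first to copies $1$ and $3$, with the other two fixed, and then to copies $2$ and $4$. This gives $h(v)^4/32\le\mathbf M[\mathcal A,\ v\in I]$. Summing over $v$,
$$\frac1{32}\sum_{v\in\Lambda}h(v)^4\le\mathbf M\big[|I|\,\mathbf 1_{\mathcal A}\big].\tag{3.6}$$

On the other hand, (3.3) and $2h(v)^2h(v')^2\le h(v)^4+h(v')^4$ give
$$\mathbf M\big[|I|^2\big]\le\sum_{v,v'\in\Lambda}\big(2h(v)G(v,v')h(v')\big)^2\le4B\sum_{v\in\Lambda}h(v)^4.\tag{3.7}$$
By the Cauchy–Schwarz inequality and (3.5)–(3.7),
$$\Big(\frac1{32}\sum_\Lambda h^4\Big)^2\le2DB\sum_\Lambda h^4,$$
which is the desired bound. ∎

## 4. Irrelevance of the long bonds

*Proof of Theorem 1.3.* Put $\ell=L^{1-\delta}$ and
$$H=\beta_c\sum J(x-y)\sigma_x\sigma_y,$$
where the sum runs over the deleted bonds. The sum converges uniformly in $\sigma$, and $d\mu/d\mu_L=e^H/\mu_L(e^H)$. By Jensen's inequality and Griffiths' first inequality, the relative entropy satisfies
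$$\mathrm{Ent}(\mu\,|\,\mu_L)=\mu(H)-\log\mu_L(e^H)\le\mu(H)-\mu_L(H)\le\mu(H).$$
Since $J(e_1)=1$, the value $\beta_c(\alpha)$ is at most the critical point of the nearest-neighbor model. Theorem 1.1 then gives
$$\mu(H)\le CL^3\sum_{|y|>\ell}|y|^{-4-\alpha-\eta_0}\le CL^3\ell^{-3-s}=CL^{-s/2}.$$
Pinsker's inequality completes the proof. ∎

Under $\mu_L$, the spins in $[-L,L]^3$ interact only with spins within distance $L^{1-\delta}$. Up to a vanishing error in total variation, the critical measure thus has a Markov property across a shell whose relative thickness tends to zero.

## Appendix A. Reflection positivity and the two-point function

We prove Lemma 2.1. The methods are standard; compare [3, Section 5] and [18, Section 3]. We give the details because we need concavity, diagonal planes, and constants independent of $\alpha$.

### A.1. Reflections

Let $\theta$ be the reflection in one of the planes $\{x_1=0\}$, $\{x_1=1/2\}$, $\{x_1=x_2\}$, or in an image of one of them under a lattice symmetry. Write $x=(t,x_\perp)$ in orthonormal coordinates normal and parallel to the plane. For $t\neq0$,
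$$|x|^{-3-\alpha}=\frac1{\Gamma(2+\alpha)}\int_0^\infty m^{1+\alpha}\,\frac{e^{-m|x|}}{|x|}\,dm,\qquad
\frac{e^{-m|x|}}{|x|}=\int_{\mathbb R^2}\frac{e^{ik\cdot x_\perp-|t|\sqrt{|k|^2+m^2}}}{\sqrt{|k|^2+m^2}}\frac{dk}{2\pi}.$$
These formulas show that the matrix $J(x-\theta y)$, indexed by sites strictly on one side of the plane, is positive semidefinite.

By the criterion of [11], the Ising measure on every finite $\theta$-symmetric set is then reflection positive. That is, $\langle\overline{F}\,\theta F\rangle\ge0$ for every function $F$ of the spins in a closed half-space bounded by the plane. This passes to the infinite-volume limit. The Cauchy–Schwarz inequality for this form, together with $\langle F'\,\theta F'\rangle\le\langle F'^2\rangle$, gives part (i).

Also, $J(x-y)\ge J(x-\theta y)$ for distinct $x,y$ on the same side of the plane. The Messager–Miracle-Solé inequality [16, 12] therefore applies: $G(x-y)\ge G(x-\theta y)$ for such $x,y$. Coordinate planes give $G(x)\le G(|x|_\infty e_1)$ and show that $G(je_1)$ is nonincreasing in $j\ge0$. Diagonal planes give $G(y)\ge G(|y|_1e_1)$. Hence
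$$G(y)\ge G(x)\qquad\text{whenever }|y|_1\le|x|_\infty.\tag{A.1}$$

### A.2. Spectral representation along a line

Let $e$ be $e_1$ or $e_1-e_2$, and let $k\perp e$. For $t\in\mathbb Z$, put
$$F(t)=\sum_{x:\ x\cdot e=t}G(x)e^{ik\cdot x}.$$
This sequence is real, even and summable.

Apply reflection positivity in the plane $\{x\cdot e=0\}$ to
$$\sum_{t\ge0}c_t\sum_{x\cdot e=t,\ |x|\le N}e^{ik\cdot x}\sigma_x,$$
with finitely many nonzero real coefficients $c_t$. Dividing by $N^2$ and letting $N\to\infty$ shows that the matrix $(F(t+t'))_{t,t'\ge0}$ is positive semidefinite. By Hamburger's theorem, $F(t)=\int\lambda^{|t|}\,\mathfrak m(d\lambda)$ for a finite positive measure $\mathfrak m$. This measure is carried by $(-1,1)$, because $F(t)\to0$. When $e=e_1$, reflection in $\{x_1=1/2\}$ shows that $(F(t+t'+1))_{t,t'\geq0}$ is positive semidefinite as well, so $\mathfrak m$ is carried by $[0,1)$.

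Since $\sum_{t\ge0}\int|\lambda|^t\,d\mathfrak m\le2\sum_{t\ge0}F(2t)<\infty$, we may sum the Fourier series under the integral:
$$\hat G(k+qe)=\int P_\lambda(q)\,\mathfrak m(d\lambda),\qquad P_\lambda(q)=\frac{1-\lambda^2}{(1-\lambda)^2+\lambda\varepsilon(q)}.\tag{A.2}$$

Let $A(q)=\int_{[0,1)}P_\lambda(q)\,d\mathfrak m$. For $\lambda\in[0,1)$, the function $1/P_\lambda$ is affine and nondecreasing in $\varepsilon(q)$. Unless $A\equiv0$, the Cauchy–Schwarz inequality gives
$$\frac1{A(q)}=\min\Big\{\int_{[0,1)}\frac{\phi(\lambda)^2}{P_\lambda(q)}\,d\mathfrak m\ :\ \int_{[0,1)}\phi\,d\mathfrak m=1\Big\}.$$
So $1/A$ is nondecreasing and concave in $\varepsilon(q)$.

### A.3. Proof of parts (ii)–(v)

*Part (ii).* This is the case $e=e_1$, in which $\hat G(k+qe)=A(q)$.

*Part (iii).* For $\lambda\in[0,1)$, the product $\varepsilon(q)P_\lambda(q)$ is nondecreasing on $(0,\pi]$. Hence so is $Z$.

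For the upper bound, let $0\le q\le q'\le\pi/2$. If $\lambda\ge0$, then $P_\lambda(q)\ge P_\lambda(q')$. If $\lambda<0$, then
$$P_\lambda(q)\ge P_\lambda(0)=\Big(1-\frac{|\lambda|\,\varepsilon(q')}{(1+|\lambda|)^2}\Big)P_\lambda(q')\ge\frac12P_\lambda(q').$$
By (A.2) with $e=e_1-e_2$, it follows that $\hat G(p_1,p_2,p_3)\ge\frac12\hat G(p_1+p_2,0,p_3)$ whenever $p_1\ge p_2\ge0$ and $p_1+p_2\le\pi$. Using this twice, and then (ii), we get
$$\hat G(p)\ge\tfrac14\hat G(|p|_1e_1)\ge\tfrac14\hat G(\pi e_1)=\tfrac1{16}Z(\pi)\qquad\text{for }|p|_1\le\pi.$$
These $p$ fill one sixth of $[-\pi,\pi]^3$, and the mean of $\hat G$ over this cube is $G(0)=1$. Thus $Z(\pi)\le96$.

*Part (iv).* Take $e=e_1-e_2$ and $A$ as above. For $\lambda<0$, the function $P_\lambda$ increases on $[0,\pi]$. So, for $q\le\pi/2$, negative values of $\lambda$ contribute to (A.2) at most
$$\hat G\big(k+\tfrac\pi2e\big)\le\hat G\big(\tfrac\pi2e_1\big)=\tfrac12Z\big(\tfrac\pi2\big)\le48.$$
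The first inequality uses (ii) and $\kappa+\pi/2\in[\pi/2,\pi]$.

*Part (v).* By (ii), $\hat G(p)\le\hat G(|p|_\infty e_1)$, which gives the first bound.

For the second, fix a Schwartz function $\phi\ge0$ such that $\phi\ge1$ on the unit ball and $\hat\phi$ is supported in the unit ball. Let $R=|x|\geq1$. By (A.1) and the first bound,
$$cR^3G(x)\le\sum_yG(y)\phi(y/R)=R^3\int\hat G(p)\hat\phi(Rp)\frac{dp}{(2\pi)^3}\le CR^3Z(1/R)\int_{|p|\le1/R}\frac{dp}{|p|^2}.$$
The last expression is at most $CR^2Z(1/R)$, which completes the proof. ∎
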